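\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\def\str#1{\mathbf{#1}}
\def\Fraisse{Fra\"{\i}ss\'e}
\def\M{\mathfrak M}
\def\down{\mathord{\downarrow}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\begin{frontmatter}
\title{Ample generics without EPPA: partial orders versus linear orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
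We show that the random poset has ample generics, which settles a question of Truss. To our knowledge, it is the first homogeneous structure in a finite relational language with ample generics whose age does not have the extension property for partial automorphisms (EPPA). The proof works for a wide family of universal quasi-metric spaces. In the opposite direction, we show that an $\omega$-categorical structure which interprets an infinite linear order never has a generic pair of automorphisms. Hence no non-trivial Roelcke precompact non-archimedean Polish group is extremely amenable and has ample generics, which answers a question of Kwiatkowska and Malicki for these groups.
\end{abstract}
\end{frontmatter}

\section{Introduction}
Let $\str N$ be a countable structure and give $G=\Aut(\str N)$ the topology of pointwise convergence. The group $G$ acts on $G^n$ by simultaneous conjugation, and an $n$-tuple of automorphisms is \emph{generic} if its orbit is comeagre.

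\begin{definition}
We say that $G$ (or $\str N$) has \emph{ample generics} if there is a generic $n$-tuple for every $n\geq 1$.
\end{definition}

This notion goes back to the proof of the small index property of the random graph by Hodges, Hodkinson, Lascar and Shelah~\cite{HHLS}. Kechris and Rosendal~\cite{KR} showed that it also makes every homomorphism from $G$ to a separable group continuous.

The combinatorial input in~\cite{HHLS} was a theorem of Hrushovski~\cite{Hru}: finite graphs have the \emph{extension property for partial automorphisms} (\emph{EPPA}). A class of finite structures has EPPA if each member $\str A$ is a substructure of a member $\str B$ such that all isomorphisms between substructures of $\str A$ are restrictions of automorphisms of $\str B$. EPPA has been the standard route to ample generics ever since, and this is a main reason for proving it. It is known for classes with forbidden homomorphisms~\cite{HL}, for metric spaces~\cite{Sol} and for many classes of metric spaces coming from metrically homogeneous graphs, the last of which were handled by Kone\v cn\'y~\cite{Kon}.

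An order closes this route. If $a<b$, then $a\mapsto b$ extends to no automorphism of a finite poset. Kwiatkowska~\cite{Kwi} proved that the countable atomless Boolean algebra has ample generics nevertheless. For homogeneous structures in finite relational languages the results have been negative. There is no generic pair for $(\mathbb Q,<)$ (Hodkinson, see~\cite{Tru,Sin}), for the universal meet-tree~\cite{Sin,KRS}, or for the universal ordered boron tree and the universal ordered poset~\cite{KM}.

The prominent remaining case is the \emph{random poset}, the \Fraisse{} limit of all finite partial orders. Kuske and Truss~\cite{KT} showed in 2001 that it has a generic automorphism, and Truss~\cite{Tru} asked about generic pairs. A negative answer was announced in~\cite{KP}, but its authors later reported a gap in the proof. In fact the answer is positive.

\begin{theorem}\label{thm:poset}
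The random poset has ample generics.
\end{theorem}

The small index property, automatic continuity and strong boundedness of its automorphism group follow by~\cite[Section~6]{KR}. These three consequences were recently announced by Lupini~\cite{Lup}, and we do not claim them as new.

A partial order can be seen as a metric space without the symmetry axiom, and we work in this generality. Distance monoids $\M$ and $\M$-spaces are defined in Section~\ref{sec:spaces}. They include the rational quasi-metric spaces, so the next theorem contains an asymmetric analogue of Solecki's result~\cite{Sol} that the rational Urysohn space has ample generics.

\begin{theorem}\label{thm:quasi}
For every distance monoid $\M$, the \Fraisse{} limit of the class of finite $\M$-spaces has ample generics.
\end{theorem}

Our other main result identifies a common cause of the negative results above. It is the \emph{linear} order, and no further $\omega$-categorical structure can compensate for it.

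\begin{theorem}\label{thm:linear}
If a countable $\omega$-categorical structure interprets an infinite linear order, possibly with parameters, then it has no generic pair of automorphisms.
\end{theorem}

Kwiatkowska and Malicki~\cite{KM} asked whether a non-trivial \emph{non-archimedean} Polish group (a closed permutation group on a countable set) can have ample generics and be \emph{extremely amenable}, that is, have a fixed point in every continuous action on a non-empty compact Hausdorff space. By~\cite{KPT}, this asks whether ample generics are compatible with the Ramsey property. They ruled out several families of examples, and the question is listed as open in~\cite{BHJN}. A non-archimedean Polish group is \emph{Roelcke precompact} if any two open subgroups $U,V$ have only finitely many double cosets $UgV$. This covers the automorphism groups of all $\omega$-categorical structures.

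\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}
\item A non-trivial, extremely amenable, Roelcke precompact non-archimedean Polish group has no generic pair.
\item A countable $\omega$-categorical NIP structure with a generic pair of automorphisms is stable. If it is homogeneous in a finite relational language, then its age has EPPA.
\end{enumerate}
\end{corollary}

We do not settle the question of Kwiatkowska and Malicki for groups which are not Roelcke precompact. We show in Proposition~\ref{prop:example} that for such groups an invariant linear order alone is no obstruction to ample generics.

\section{Preliminaries}
We use standard \Fraisse{} theory, see~\cite{Hod}. Throughout, $F$ is the free group on $s_1,\ldots,s_n$ and $\Sigma=\{s_1^{\pm1},\ldots,s_n^{\pm1}\}$ is the set of \emph{letters}. Elements of $F$ are identified with reduced words.

\subsection{$\M$-spaces}\label{sec:spaces}
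\begin{definition}
A \emph{distance monoid} is a non-trivial countable monoid $\M=(M,\oplus,0)$, not necessarily commutative, with a partial order $\preceq$ such that
\begin{enumerate}
\item[(D1)] $0$ is the least element and any two elements $a,b$ have an infimum $a\wedge b$,
\item[(D2)] $a\oplus(b\wedge c)=(a\oplus b)\wedge(a\oplus c)$ and $(b\wedge c)\oplus a=(b\oplus a)\wedge(c\oplus a)$, and
\item[(D3)] for every finite $S\subseteq M$ and every $\delta\in M$, there are only finitely many elements of the form $\delta\wedge(a_1\oplus\cdots\oplus a_k)$ with $k\geq0$ and $a_1,\ldots,a_k\in S$.
\end{enumerate}
\end{definition}
By (D2), $\oplus$ is monotone. Hence $a,b\preceq a\oplus b$, and finite sets have upper bounds.

A \emph{prespace} is a set $X$ with a function $d\colon X^2\to M$ such that $d(x,x)=0$ and $d(x,z)\preceq d(x,y)\oplus d(y,z)$ for all $x,y,z$. It is an \emph{$\M$-space} if moreover $d(x,y)=d(y,x)=0$ implies $x=y$. Identifying such pairs turns a prespace $X$ into an $\M$-space $\overline X$, and the quotient map preserves distances. We say that $X$ has \emph{finite range} if $d$ takes finitely many values. We regard $\M$-spaces as structures with one binary relation for each distance.

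\begin{example}\label{ex}\leavevmode
\begin{enumerate}
\item For $\M=(\{0,1\},\max,0)$, the $\M$-spaces are exactly the partial orders, where $x\leq y$ means $d(x,y)=0$.
\item The monoids $(\mathbb Q_{\geq0},+,0)$, $(\mathbb N,+,0)$ and $\{0,\ldots,\delta\}$ with truncated addition give the rational, integer and bounded integer quasi-metric spaces.
\end{enumerate}
\end{example}

We will use a directed version of the usual shortest-path metric. Let $V$ be the vertex set of a directed multigraph whose \emph{arrows} have lengths from a finite subset of $M$, and let $\delta\in M$. The length $\|P\|$ of a directed walk $P$ is the sum of the lengths of its arrows, taken in order. The \emph{walk distance with cap $\delta$} is
$$d(x,y)=\bigwedge\bigl(\{\delta\}\cup\{\delta\wedge\|P\| : P\text{ is a walk from $x$ to $y$}\}\bigr).$$
By (D3), $d$ is well defined and has finite range, and $d(x,y)=\delta\wedge\|P_1\|\wedge\cdots\wedge\|P_k\|$ for finitely many walks $P_i$. By (D2), $d(x,y)\oplus d(y,z)$ is then an infimum of terms each of which is at least $\delta$ or is the length of a walk from $x$ to $z$. So $(V,d)$ is a prespace. Every permutation of $V$ which preserves the arrows and their lengths is an isometry.

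\begin{lemma}\label{lem:amalgam}
Let $X_1,X_2$ be prespaces of finite range which agree on $X_1\cap X_2$. Then some prespace of finite range on $X_1\cup X_2$ extends both. If $F$ acts on $X_1$ and $X_2$ by isometries and the actions agree on $X_1\cap X_2$, then $F$ acts on this prespace by isometries.
\end{lemma}
\begin{proof}
For every ordered pair inside $X_1$ or $X_2$ take an arrow whose length is its distance, and let the cap be an upper bound of all these lengths. In a walk with both ends in $X_1$, each excursion outside $X_1$ runs in $X_2$ between two points of $X_1\cap X_2$. Replacing it by a single arrow does not increase the length. So the walk distance extends that of $X_1$, and likewise that of $X_2$. The action of $F$ preserves the arrows.
\end{proof}

In particular, the finite $\M$-spaces form a \Fraisse{} class.

\subsection{Ample generics for \Fraisse{} limits}
Let $\mathcal K$ be a \Fraisse{} class of finite relational structures. An \emph{$n$-system} is a member $A$ of $\mathcal K$ together with partial automorphisms $p_s$, $s\in\Sigma$, where $p_{s^{-1}}=p_s^{-1}$. An \emph{embedding} of $n$-systems $(A,(p_s))\to(B,(q_s))$ is an embedding $e\colon A\to B$ such that $e(p_sa)=q_se(a)$ for all $s\in\Sigma$ and $a\in\dom(p_s)$.

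\begin{fact}[{\cite[Theorem~6.2]{KR}, see also~\cite{Iva}}]\label{fact:KR}
The \Fraisse{} limit of $\mathcal K$ has a generic $n$-tuple of automorphisms if and only if the following hold.
\begin{enumerate}
\item \emph{(Joint embedding.)} Any two $n$-systems embed into a third one.
\item \emph{(Weak amalgamation.)} Every $n$-system $A$ has an embedding $\kappa\colon A\to B$ such that for all embeddings $e_i\colon B\to B_i$, $i=1,2$, there are an $n$-system $C$ and embeddings $f_i\colon B_i\to C$ with $f_1e_1\kappa=f_2e_2\kappa$.
\end{enumerate}
\end{fact}

\section{The quasi-metric case}\label{sec:quasi}
Fix $\M$ and $n$. In this section a \emph{system} is an $n$-system on a finite $\M$-space. An \emph{$F$-space} is an $\M$-space of finite range, possibly infinite, on which $F$ acts by isometries. Embeddings of systems into $F$-spaces are defined as above. Every finite subset $B$ of an $F$-space is a system, with $p_s$ the restriction of $s$ to $B\cap s^{-1}B$. Our goal is the following proposition.

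\begin{prop}\label{prop:rigid}
For every system $A$ there are an $F$-space $\overline X$, a system $B$ and embeddings $\iota\colon A\to\overline X$ and $\kappa\colon A\to B$ with the following property. For every embedding $e$ of $B$ into an $F$-space $Z$ there is an $F$-equivariant isometric embedding $\hat e\colon\overline X\to Z$ with $\hat e\iota=e\kappa$.
\end{prop}

\subsection{Motivation}
EPPA helps with weak amalgamation because it closes up the orbits of the points of $A$, after which no extension can change them. We leave the orbits infinite, and add finitely many points which determine their isomorphism type.

Consider a single point $a$ of a poset, and suppose that we want to force the points $wa$, $w\in F$, to form an antichain. Take a new point $\ell_s$ for each letter $s$ and require
$$\ell_s\leq sa,\qquad \ell_s\leq s\ell_t\ \text{ for all letters }t\neq s^{-1},\qquad \ell_s\not\leq a.$$
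These finitely many conditions imply, by induction, that $\ell_s\leq wa$ for every word $w$ beginning with $s$. Therefore $wa\not\leq a$ for every $w\neq1$, as we wanted. The conditions are consistent: start with the antichain and add a formal lower bound for each half of the Cayley tree.

For a general system we split each half of the tree into finitely many pieces according to the distances to $A$, and give each piece its own lower bound. Auxiliary points which protect incomparabilities appear, for one automorphism, in~\cite{KT}. Determining an infinite free group action by a finite extension is also at the heart of~\cite{Kwi} and of Doucha's projectively isolated subshifts~\cite{Dou}.

\subsection{Unfolding a system}
Fix a system $A$ and let $\delta\neq0$ be an upper bound of its distances. It suffices to prove Proposition~\ref{prop:rigid} for a larger system. We therefore add to $A$ a point $o$ which is at distance $\delta$ to and from all other points and which is fixed by every $p_s$.

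We unfold $A$ along the Cayley tree in the standard way (cf.~\cite{HL}). Let $X=F\times A$, with $F$ acting by $v(w,a)=(vw,a)$. Take the arrows
\begin{align*}
(w,a)&\to(w,b)&&\text{of length $d(a,b)$, for $w\in F$ and $a,b\in A$,}\\
(ws,a)&\to(w,p_sa)&&\text{of length $0$, for $w\in F$, $s\in\Sigma$ and $a\in\dom(p_s)$.}
\end{align*}
The reverse of an arrow of the second kind is again an arrow, for the letter $s^{-1}$. Give $X$ the walk distance with cap $\Delta=\delta\oplus\delta$. Any two points are joined, through the copies of $o$, by a walk of length at most $\Delta$. So every distance $d(x,y)$ is the infimum of the lengths of finitely many walks from $x$ to $y$.

For $s\in\Sigma$ let $X_s$ be the set of all $(w,a)$ such that $w$ begins with $s$. The \emph{profile} of $x\in X$ is the function $\tau_x\colon A\to M$ given by $\tau_x(b)=d(x,(1,b))$. There are finitely many profiles.

\begin{lemma}\label{lem:unfold}\leavevmode
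\begin{enumerate}
\item The map $a\mapsto(1,a)$ induces an embedding $\iota$ of the system $A$ into the $F$-space $\overline X$.
\item If $x\in X\setminus X_{s^{-1}}$, then $sx\in X_s$, and for every $b\in A$ we have
$$\tau_{sx}(b)=\bigwedge_{a\in\dom(p_s)}\tau_x(a)\oplus d(p_sa,b).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a walk with both ends in $\{1\}\times A$. If it leaves this set, then at a longest word $ws$ which it visits, it contains a segment
$$(w,p_sa)\to(ws,a)\to\cdots\to(ws,b)\to(w,p_sb)$$
whose inner points lie in $\{ws\}\times A$. This segment has length at least $d(a,b)=d(p_sa,p_sb)$, so we can replace it by a single arrow. After finitely many such steps the walk stays in $\{1\}\times A$. Hence $a\mapsto(1,a)$ preserves distances. The points $s(1,a)$ and $(1,p_sa)$ are identified in $\overline X$, which proves the first part.

In the second part, $sx\in X_s$ is clear. Every walk from $sx$ to $(1,b)$ leaves $X_s$, and it can do so only by an arrow $(s,a)\to(1,p_sa)$. Since $d(sx,(s,a))=\tau_x(a)$, the walk has length at least $\tau_x(a)\oplus d(p_sa,b)$. This gives $\succeq$, and $\preceq$ is the triangle inequality.
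\end{proof}

Partition $X$ into finitely many \emph{cells}: the singletons $\{(1,a)\}$, and the non-empty sets of the form $\{x\in X_s:\tau_x=\tau\}$. All points of a cell have the same profile. Lemma~\ref{lem:unfold} gives the following.

\begin{observation}\label{obs:cells}
If a cell $C'$ is not contained in $X_{s^{-1}}$, then $sC'$ is contained in a single cell.
\end{observation}

\subsection{Constructing the witness}
Let $\mathcal D$ be the family of all sets $wC$, where $w\in F$ and $C$ is a cell. Let $Y$ consist of $X$ and a new point $\ell_D$ for each $D\in\mathcal D$. Extend the action of $F$ by $w\ell_D=\ell_{wD}$. Give $Y$ the walk distance with cap $\Delta$ for the arrows
\begin{align*}
x&\to y&&\text{of length $d(x,y)$, for $x,y\in X$,}\\
\ell_D&\to x&&\text{of length $0$, for $x\in D$,}\\
\ell_D&\to\ell_{D'}&&\text{of length $0$, for $D'\subseteq D$.}
\end{align*}
No arrow leaves $X$, so the distances in $X$ do not change. If $C$ is a cell, then every walk from $\ell_C$ to $X$ enters $X$ at a point of $C$, and all these points have the same profile. Hence
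\begin{equation}\label{eq:profile}
d(\ell_C,(1,b))=d(x,(1,b))\qquad\text{for all }x\in C\text{ and }b\in A.
\end{equation}

Let $B$ be the finite subset of the $F$-space $\overline Y$ formed by the points $(1,a)$, $\ell_C$ and $\ell_{sC}$, where $a\in A$, $s\in\Sigma$ and $C$ is a cell. (We use the same names for points of $Y$ and their classes.) We regard $B$ as a system. Then $\kappa(a)=(1,a)$ is an embedding of systems.

\subsection{Extending embeddings}
Let $e$ be an embedding of $B$ into an $F$-space $Z$, and define $\hat e\colon X\to Z$ by $\hat e(w,a)=w\,e(1,a)$. This map is equivariant. We show that it preserves distances. It then descends to $\overline X$, and Proposition~\ref{prop:rigid} follows.

Since $e\kappa$ is an embedding of the system $A$, the map $\hat e$ sends the ends of each arrow defining $X$ to points whose distance is the length of that arrow. By the triangle inequality,
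\begin{equation}\label{eq:upper}
d(\hat e(x),\hat e(y))\preceq d(x,y)\qquad\text{for all }x,y\in X.
\end{equation}

Next we claim that
\begin{equation}\label{eq:below}
d(e(\ell_C),\hat e(x))=0\qquad\text{whenever $C$ is a cell and }x\in C.
\end{equation}
Let $x=(w,a)$ and use induction on the length of $w$. For $w=1$ we have $x\in B$ and $d(\ell_C,x)=0$. Otherwise $x=sx'$, where $x'\notin X_{s^{-1}}$ has a shorter word. Let $C'$ be the cell of $x'$. By Observation~\ref{obs:cells} we have $sC'\subseteq C$, so $d(\ell_C,\ell_{sC'})=0$. Both $\ell_{C'}$ and $\ell_{sC'}=s\ell_{C'}$ lie in $B$, hence $e(\ell_{sC'})=s\,e(\ell_{C'})$. Therefore
$$d(e(\ell_C),\hat e(x))\preceq d(e(\ell_C),e(\ell_{sC'}))\oplus d(s\,e(\ell_{C'}),s\,\hat e(x'))=0\oplus0,$$
which proves~\eqref{eq:below}.

Finally, let $x$ lie in a cell $C$ and let $b\in A$. By~\eqref{eq:profile} and~\eqref{eq:below},
$$d(x,(1,b))=d(e(\ell_C),e(1,b))\preceq d(e(\ell_C),\hat e(x))\oplus d(\hat e(x),\hat e(1,b))=d(\hat e(x),\hat e(1,b)).$$
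So~\eqref{eq:upper} is an equality for $y\in\{1\}\times A$, and by equivariance for all $y$. This proves Proposition~\ref{prop:rigid}.\qed

\subsection{Remarks}
\begin{enumerate}
\item Asymmetry is essential. If the arrows at $\ell_D$ went in both directions, they would create shortcuts between the points of $D$.
\item The system $B$ controls the orbits of the points of $A$, but not those of the points $\ell_C$. Weak amalgamation asks for no more than this.
\end{enumerate}

\section{The linearly ordered case}\label{sec:linear}
A \emph{cut} of a linear order $L$ is a downward closed subset, possibly $\emptyset$ or $L$. This section is devoted to the following proposition.

\begin{prop}\label{prop:linear}
Let $G$ be a closed permutation group on a countable set $N$. Suppose that an open subgroup $H$ of $G$ acts continuously and non-trivially by automorphisms on a countable linear order $L$, and that every open subgroup of $H$ fixes only finitely many cuts of $L$. Then $G$ has no generic pair.
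\end{prop}

As in Hodkinson's proof for $(\mathbb Q,<)$, we show that finitely many values of $f$ and $g$ never determine the order on an orbit of $\langle f,g\rangle$. In $\mathbb Q$ one can extend $f$ and $g$ point by point until the orbit has passed everything decided so far. In general this fails, because each new point may define new cuts further ahead. We will instead construct the whole of $f$ first, and then choose $g$ so that it jumps over all the places where $f$ gets stuck.

\subsection{Conditions and cuts}
We regard $H$ as a closed permutation group on the disjoint union $\Omega=N\cup L$, and write $H_{(D)}$ for the pointwise stabiliser of a finite set $D\subseteq\Omega$. A \emph{condition} $p$ is the restriction of an element of $H$ to a finite set, and $[p]$ is the set of its extensions in $H$. For $h\in[p]$ we have
$$[p]=hH_{(\dom p)}=H_{(\ran p)}h.$$

The cuts form a compact subspace $\widehat L$ of $2^L$. It is linearly ordered by inclusion, and every non-empty closed subset has a largest element. For $y\in L$ put $\down y=\{v\in L:v\leq y\}$. Let $\Fix(p)$ be the set of cuts fixed by all elements of $[p]$. These cuts are fixed by $H_{(\dom p)}$ and by $H_{(\ran p)}$, so $\Fix(p)$ is finite.

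\begin{lemma}\label{lem:move}
Let $p$ be a condition and let $E$ be a finite set of cuts disjoint from $\Fix(p)$. Then there are a condition $p'\supseteq p$ and an open set $W\supseteq E$ such that every element of $[p']$ moves every cut in $W$.
\end{lemma}
\begin{proof}
Put $U=H_{(\dom p)}$. For $z\in E$, the set $\{h\in[p]:hz=z\}$ is either empty or a coset of the stabiliser of $z$ in $U$. In the latter case $U$ moves $z$, as $z\notin\Fix(p)$. Since $U$ preserves the linear order of $\widehat L$, the orbit of $z$ is infinite and the stabiliser has infinite index. By Neumann's lemma~\cite{Neu}, no group is covered by finitely many cosets of subgroups of infinite index. Hence some $h\in[p]$ moves every cut in $E$.

For each $z\in E$ choose $y_z\in L$ such that $z$ contains exactly one of $y_z$ and $hy_z$. Let $p'$ extend $p$ by the pairs $y_z\mapsto hy_z$, and let $W$ be the set of cuts which separate at least one of these pairs.
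\end{proof}

\begin{lemma}\label{lem:collapse}
For every condition $q$ there is a finite set $E$ of cuts such that for every compact $K\subseteq\widehat L\setminus E$, some $g\in[q]$ moves every cut in $K$.
\end{lemma}
\begin{proof}
Put $U=H_{(\ran q)}$. Let $T$ be the closure in $\widehat L^L$ of the set of functions $y\mapsto\down(gy)$ with $g\in[q]$. It is compact and invariant under the coordinatewise action of $U$. Enumerate $L$ and maximise the coordinates over $T$ one after another. This gives a decreasing sequence of non-empty compact $U$-invariant sets whose intersection is a single function $\varphi\in T$. The values of $\varphi$ are fixed by $U$, so there are finitely many of them. Let $E$ consist of these values and of all cuts which are unions of fibres of $\varphi$.

Let $z\notin E$. There are $y\in z$ and $y'\notin z$ with $\varphi(y)=\varphi(y')$, and this value differs from $z$ at some point $v\in L$. Let $W_z$ be the open set of cuts which agree with $z$ at $y$, $y'$ and $v$. Suppose that $g\in[q]$ satisfies the requirement
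\begin{center}
both $\down(gy)$ and $\down(gy')$ agree with $\varphi(y)$ at $v$.
\end{center}
For $z'\in W_z$ we have $\down(gy)\subseteq gz'\subseteq\down(gy')$. Thus $gz'$ agrees with $\varphi(y)$ at $v$, and so $gz'\neq z'$.

Cover $K$ by finitely many sets $W_z$. As $\varphi\in T$, some $g\in[q]$ satisfies all the corresponding requirements.
\end{proof}

\subsection{Constructing a cofinal orbit}
Let $c$ be a non-empty cut without a largest element, and let $D$ be a finite set such that $H_{(D)}$ fixes $c$. Call $y\in c$ \emph{high over $D$} if its $H_{(D)}$-orbit is cofinal in $c$. The downward closure of this orbit is one of the finitely many cuts fixed by $H_{(D)}$. Hence \emph{all sufficiently large elements of $c$ are high over $D$}.

\begin{lemma}\label{lem:cofinal}
Let $p$ be a condition and let $c\in\Fix(p)$ be non-empty and without a largest element. Then there are $f\in[p]$ and $y_0\in c$ such that the sequence $(f^ky_0)_{k\geq0}$ is increasing and cofinal in $c$.
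\end{lemma}
\begin{proof}
Enumerate $\Omega$ as $a_0,a_1,\ldots$. We construct conditions $p=p_0\subseteq p_1\subseteq\cdots$ and points $y_k\in c$ such that $y_k$ is high over $\dom p_k$. Start with any $y_0$ which is high over $\dom p$.

Given $p_k$ and $y_k$, pick $h\in[p_k]$ and put $b=h^{-1}a_k$. As $y_k$ is high, there is $u\in H_{(\dom p_k)}$ such that $uy_k$ is high over $\dom p_k\cup\{b\}$. Then $y_k$ is high over $D=\dom p_k\cup\{u^{-1}b\}$. The restriction $p'$ of $hu$ to $D$ extends $p_k$ and has $a_k$ in its range.

The set $\{h'y_k:h'\in[p']\}=huH_{(D)}y_k$ is cofinal in $c$. Choose $h'\in[p']$ so that $y_{k+1}=h'y_k$ is greater than $y_k$, greater than $a_k$ if $a_k\in c$, and high over $D\cup\{y_k,a_k\}$. Let $p_{k+1}$ be the restriction of $h'$ to $D\cup\{y_k,a_k\}$.

The union $f$ of the conditions $p_k$ is a permutation of $\Omega$. It lies in $H$, because $H$ is closed, and $f^ky_0=y_k$ for all $k$.
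\end{proof}

\subsection{Changing the order of an orbit}
In this subsection $F$ has two generators. For $x\in L$ and $f,g\in H$ put
$$P_x(f,g)=\{(w,w')\in F^2: w(f,g)x<w'(f,g)x\}.$$

\begin{lemma}\label{lem:flip}
Let $p,q$ be conditions and let $x\in L\cap\dom p$ satisfy $px\neq x$. Then $P_x$ is not constant on $[p]\times[q]$.
\end{lemma}
\begin{proof}
Let $c$ be the least cut in $\Fix(p)\cap\Fix(q)$ which contains $x$. It exists, since this set is finite and contains $L$. If $c$ had a largest element $m$, then $[p]$ and $[q]$ would fix $m$. Thus $m\neq x$, and $c\setminus\{m\}$ would contradict the choice of $c$. So $c$ has no largest element. We now make four choices.
\begin{enumerate}
\item By Lemma~\ref{lem:move}, take $q'\supseteq q$ and an open $W\supseteq\Fix(p)\setminus\Fix(q)$ such that every element of $[q']$ moves every cut in $W$.
\item Let $E$ be given by Lemma~\ref{lem:collapse} for $q'$.
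\item By Lemma~\ref{lem:move}, take $p'\supseteq p$ such that every element of $[p']$ moves every cut in $E\setminus\Fix(p)$.
\item Let $f\in[p']$ and $y_0$ be given by Lemma~\ref{lem:cofinal} for $p'$ and $c$.
\end{enumerate}
The set
$$K=\{z\in\widehat L\setminus W: fz=z,\ x\in z,\ y_0\notin z\}$$
is compact. A cut $z\in K\cap E$ would lie in $\Fix(p)$ by the third choice, and then in $\Fix(q)$ by the first one. This is impossible, as $x\in z\subsetneq c$. So $K$ is disjoint from $E$, and some $g\in[q']$ moves every cut in $K\cup W$.

The downward closure of the orbit $\langle f,g\rangle x$ contains $x$ and is fixed by $f$ and $g$. It does not lie in $K\cup W$, so it contains $y_0$. Hence there is a word $w$ such that $y=w(f,g)x\geq y_0$. Note that $y\in c$, and that the points $f^ky$ are eventually above any given element of $c$.

Choose a condition $r$ with $q\subseteq r\subseteq g$ which contains all values of $g$ used in computing $w(f,g)x$. Then $w(f,g')x=y$ for every $g'\in[r]$. Fix $k$ such that $v=f^ky$ is high over both $\dom r$ and $\ran r$. The sets
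$$\{g'v:g'\in[r]\}=gH_{(\dom r)}v\qquad\text{and}\qquad\{g'^{-1}v:g'\in[r]\}=g^{-1}H_{(\ran r)}v$$
are cofinal in $c$. So there are $g_1,g_2\in[r]$ with $g_1v>v$ and $g_2^{-1}v>v$, that is, $g_2v<v$. The pair $(s_1^kw,s_2s_1^kw)$ belongs to $P_x(f,g_1)$ but not to $P_x(f,g_2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Choose $x\in L$ which is moved by $H$. Then $O=\{(f,g)\in H^2:fx\neq x\}$ is a non-empty open subset of $G^2$. The map $P_x\colon O\to2^{F^2}$ is continuous, so by Lemma~\ref{lem:flip} its fibres are nowhere dense.

Let $\mathcal C$ be an orbit of $G$ on $G^2$. Since $H$ has countable index, $\mathcal C\cap H^2$ is a union of countably many $H$-orbits. For $f,g,h\in H$ we have $P_x(hfh^{-1},hgh^{-1})=P_{h^{-1}x}(f,g)$, so $P_x$ takes only countably many values on each of them. Therefore $\mathcal C\cap O$ is meagre, and $\mathcal C$ is not comeagre.
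\end{proof}

\subsection{The finiteness assumption is needed}
\begin{prop}\label{prop:example}
There is a countable linearly ordered structure whose automorphism group is non-trivial and has ample generics.
\end{prop}
\begin{proof}
Consider countable linear orders with an arbitrary binary operation $\circ$. If $B_1$ and $B_2$ intersect in a common substructure $A$, possibly empty, define $B_1*_AB_2$ on their union as follows. For $x\in B_1\setminus A$ and $y\in B_2\setminus A$ put $x\circ y=x$ and $y\circ x=y$. Put $y<x$ if $y<a<x$ for some $a\in A$, and $x<y$ otherwise. Actions of $F$ on $B_1$ and $B_2$ which agree on $A$ combine to an action on $B_1*_AB_2$.

We claim that any $n$ partial automorphisms of a structure $A$ generated by $a_1,\ldots,a_m$ extend to an action of $F$ on a finitely generated structure $B\supseteq A$. By repeated amalgamation, they extend to an action on a countable structure $A'$, which we may assume to be generated by the points $wa_j$. Above $A'$ add points $t_w$, $w\in F$, ordered by a left-invariant order of $F$. Above these add fixed points $c_1,\ldots,c_m$ and $c_s$, $s\in\Sigma$. Put $vt_w=t_{vw}$, $c_s\circ t_w=t_{ws}$ and $c_j\circ t_w=wa_j$, and put $x\circ y=x$ for all other new pairs. The result is generated by $t_1$ and the new fixed points, which proves the claim.

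Start with the two-element chain with $x\circ y=x$. Close under finitely generated substructures, under amalgams over such substructures, and under one choice of $B$ for each instance of the claim in which the domains are finitely generated. We get a \Fraisse{} class of finitely generated structures with countably many isomorphism types. Its limit $\str N$ has a non-trivial automorphism, since the two points of the chain generate isomorphic substructures.

Apply Fact~\ref{fact:KR} to $\str N$, presented with a relation for each orbit of tuples. By the claim, every $n$-system $A$ embeds into a member $B$ of our class with an action of $F$. Joint embedding follows by using $*_\emptyset$. For weak amalgamation, let $T\supseteq A$ be a finite generating set of $B$, and consider the $n$-system $T\cup\bigcup_{s\in\Sigma}sT$. Any two of its extensions embed into members $B_1,B_2$ with actions of $F$. The resulting embeddings of $T$ extend to equivariant embeddings of $B$, so a finite subset of $B_1*_BB_2$ is the required amalgam.
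\end{proof}

\section{Conclusion}
It remains to deduce the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:poset} and~\ref{thm:quasi}]
We check the conditions of Fact~\ref{fact:KR} for each $n$. By Proposition~\ref{prop:rigid}, every system embeds into an $F$-space. Two systems therefore embed into a common $F$-space by Lemma~\ref{lem:amalgam}, and so into the system formed by the union of their images.

Given a system $A$, take $\overline X$, $B$, $\iota$ and $\kappa$ from Proposition~\ref{prop:rigid}, and let $e_i\colon B\to B_i$, $i=1,2$, be embeddings. Regard $B_i$ as embedded in an $F$-space $Z_i$. We get equivariant isometric embeddings $\hat e_i\colon\overline X\to Z_i$ with $\hat e_i\iota=e_i\kappa$. Glue $Z_1$ and $Z_2$ along these copies of $\overline X$, apply Lemma~\ref{lem:amalgam} and pass to the associated $\M$-space. The union of the images of $B_1$ and $B_2$ in this $F$-space is a system in which $e_1\kappa$ and $e_2\kappa$ agree. This proves Theorem~\ref{thm:quasi}, and Theorem~\ref{thm:poset} is the first case of Example~\ref{ex}.
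\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $L$ be the interpreted order and let $H$ be the pointwise stabiliser of the finitely many parameters. Then $H$ is open and acts continuously on $L$. By the Ryll-Nardzewski theorem, every open subgroup of $H$ has finitely many orbits on $L$, so it fixes finitely many cuts. As $L$ is infinite, the action is non-trivial. Proposition~\ref{prop:linear} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the first part, let $V$ be a proper open subgroup of the group $G$. Extreme amenability gives a fixed point in the compact space of linear orders on $L=G/V$. By Roelcke precompactness, every open subgroup has finitely many orbits on $L$. Apply Proposition~\ref{prop:linear} with $H=G$.

For the second part, Simon~\cite{Sim} proved that every unstable $\omega$-categorical NIP structure interprets an infinite linear order, so stability follows from Theorem~\ref{thm:linear}. A countable stable homogeneous structure in a finite relational language is the union of a chain of finite homogeneous substructures~\cite{Lac}, and these witness EPPA.
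\end{proof}

Two problems remain. The first is the question of Kwiatkowska and Malicki in full generality. By Proposition~\ref{prop:example}, a negative answer must use more of the Ramsey property than the existence of an invariant order. The second is whether our lower bounds are essentially the only alternative to EPPA: if a homogeneous structure in a finite relational language has ample generics and does not have the strict order property, must its age have EPPA?

\begin{thebibliography}{99}

\bibitem{BHJN}
S.~Brenner, J.~Hubi\v cka, C.~Jahel and J.~Ne\v set\v ril.
Parity obstructions to precompact Ramsey expansions.
arXiv:2611.38698, 2026.

\bibitem{Dou}
M.~Doucha.
Strong topological Rokhlin property, shadowing, and symbolic dynamics of countable groups.
arXiv:2211.08145, 2022.

\bibitem{HL}
B.~Herwig and D.~Lascar.
Extending partial automorphisms and the profinite topology on free groups.
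\emph{Trans. Amer. Math. Soc.}, 352:1985--2021, 2000.

\bibitem{Hod}
W.~Hodges.
\emph{Model Theory}. Cambridge University Press, 1993.

\bibitem{HHLS}
W.~Hodges, I.~Hodkinson, D.~Lascar and S.~Shelah.
The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph.
\emph{J. London Math. Soc.}, 48:204--218, 1993.

\bibitem{Hru}
E.~Hrushovski.
Extending partial isomorphisms of graphs.
\emph{Combinatorica}, 12:411--416, 1992.

\bibitem{Iva}
A.~A.~Ivanov.
Generic expansions of $\omega$-categorical structures and semantics of generalized quantifiers.
\emph{J. Symbolic Logic}, 64:775--789, 1999.

\bibitem{KRS}
I.~Kaplan, T.~Rzepecki and D.~Siniora.
On the automorphism group of the universal homogeneous meet-tree.
\emph{J. Symbolic Logic}, 86:1508--1540, 2021.

\bibitem{KPT}
A.~S.~Kechris, V.~G.~Pestov and S.~Todor\v cevi\'c.
\Fraisse{} limits, Ramsey theory, and topological dynamics of automorphism groups.
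\emph{Geom. Funct. Anal.}, 15:106--189, 2005.

\bibitem{KR}
A.~S.~Kechris and C.~Rosendal.
Turbulence, amalgamation, and generic automorphisms of homogeneous structures.
\emph{Proc. London Math. Soc.}, 94:302--350, 2007.

\bibitem{Kon}
M.~Kone\v cn\'y.
Extending partial isometries of antipodal graphs.
arXiv:1901.04426, 2019.

\bibitem{KT}
D.~Kuske and J.~K.~Truss.
Generic automorphisms of the universal partial order.
\emph{Proc. Amer. Math. Soc.}, 129:1939--1948, 2001.

\bibitem{Kwi}
A.~Kwiatkowska.
The group of homeomorphisms of the Cantor set has ample generics.
\emph{Bull. London Math. Soc.}, 44:1132--1146, 2012.

\bibitem{KM}
A.~Kwiatkowska and M.~Malicki.
Ordered structures and large conjugacy classes.
\emph{J. Algebra}, 557:67--96, 2020.

\bibitem{KP}
A.~Kwiatkowska and A.~Panagiotopoulos.
The automorphism group of the random poset does not admit a generic pair.
Preprint, 2020.

\bibitem{Lac}
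A.~H.~Lachlan.
Homogeneous structures.
In \emph{Proceedings of the International Congress of Mathematicians (Berkeley, 1986)}, pages 314--321.

\bibitem{Lup}
Lupini.
Small index, automatic continuity, and strong boundedness for the random poset.
Preprint, 2026. doi:10.5281/zenodo.23916046.

\bibitem{Neu}
B.~H.~Neumann.
Groups covered by permutable subsets.
\emph{J. London Math. Soc.}, 29:236--248, 1954.

\bibitem{Sim}
P.~Simon.
Linear orders in NIP structures.
\emph{Adv. Math.}, 393:108069, 2021.

\bibitem{Sin}
D.~Siniora.
\emph{Automorphism Groups of Homogeneous Structures}.
PhD thesis, University of Leeds, 2017.

\bibitem{Sol}
S.~Solecki.
Extending partial isometries.
\emph{Israel J. Math.}, 150:315--331, 2005.

\bibitem{Tru}
J.~K.~Truss.
On notions of genericity and mutual genericity.
\emph{J. Symbolic Logic}, 72:755--766, 2007.

\end{thebibliography}
\end{document}
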